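# Termination of flips in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal model program of a projective log canonical pair of dimension at most five terminates. The boundary may be real, and no effectivity, bigness or scaling is assumed. The main new tool, valid in every dimension, extends the inequality $\operatorname{age}(g)+\operatorname{age}(g^{-1})\le n$ from quotient singularities to all klt singularities.

## 1. Introduction

We work over $\mathbb C$. Han and Liu [HL, Theorem 1.1] proved that lc flips terminate in dimension $d$ under two hypotheses in that dimension:

1. the ACC for minimal log discrepancies (mlds) of exceptionally non-canonical pairs with coefficients in a finite set;
2. the termination of $\mathbb Q$-factorial terminal flips.

For $d=4$ the second hypothesis was known, so they obtained a conditional theorem for fourfolds.

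The best unconditional results known to me are the following.

* Termination holds in dimension three [Kaw, Sho96], and for projective lc fourfolds with rational boundary [OAI].
* Birkar's induction [Bir07] gains one dimension for pairs with $K_X+B$ effective.
* In every dimension, termination holds for projective klt pairs with $B$ or $K_X+B$ big [Has], and for klt programs with rational boundary run with scaling (see [HW], which builds on work of OpenAI).
* Landi [La] proved lower semicontinuity of mlds. By [Sho04], this reduces termination to the ACC conjecture for mlds, which is open even for threefolds.

These results do not cover arbitrary programs starting from a smooth projective uniruled fivefold. For projective pairs of dimension at most five, we remove both hypotheses of [HL].

**Theorem A.** *Let $(X,B)$ be a projective lc pair of dimension at most five, where $B$ is an $\mathbb R$-divisor. Then every $(K_X+B)$-MMP terminates. In particular, there is no infinite sequence of flips.*

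**Corollary B.** *Every sequence of flips of a projective lc sixfold pair with $K_X+B\sim_{\mathbb R}M\ge0$ terminates.*

A *valuation* over $X$ will mean $v=m\operatorname{ord}_E$, where $E$ is a prime divisor over $X$ and $m\in\mathbb Z_{\ge0}$. Its log discrepancy is $A_{X,B}(v)=m\,a(E,X,B)$, and $A_X=A_{X,0}$. For a $\mathbb Q$-Cartier divisor $D$, the number $v(D)$ is defined by pullback. Note that $A_X(v)\equiv-v(K_X)\pmod{\mathbb Z}$.

Theorem A rests on two new results that hold in every dimension.

**Theorem C.** *Let $(X_i,B_i)$ be a sequence of flips of projective $\mathbb Q$-factorial klt pairs. Then the set*
$$\{a(E,X_i,B_i)\mid i\ge0,\ \operatorname{codim}\operatorname{center}_{X_i}E\le5\}$$
*has finite intersection with every bounded interval.*

**Theorem D.** *Let $X$ be a klt variety, $D_1,\dots,D_l$ $\mathbb Q$-Cartier Weil divisors on $X$, and $v$ a valuation over $X$. There are valuations $v_+,v_-$ over $X$ such that $v_\pm(D_j)\equiv\pm v(D_j)\pmod{\mathbb Z}$ for all $j$, and*
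$$A_X(v_+)+A_X(v_-)\le\operatorname{codim}\operatorname{center}_Xv .$$

Isolated cyclic quotient singularities show that the bound is sharp.

**Method and credit.** If log discrepancies had unbounded denominators along a sequence of fivefold flips, Theorem D would produce many valuations with log discrepancy below $2+\varepsilon$. A difficulty function in the style of [AHK] shows that there are too few of them.

The idea of bounding indices by exhibiting too many residues modulo $\mathbb Z$ appears in [HW], following OpenAI. The local bound used there has an unspecified constant, whereas our argument needs the sharp one.

We prove Theorem D by applying Krull's principal ideal theorem to a space of nodal curve germs. This space is inspired by [Dr], and its dimension count by [DL, EMY]. Section 3 is a local version of the technique of [Xu, CT], which removes intersections with exceptional divisors by attaching rational curves.

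Besides the standard MMP [KM, BCHM], the principal quoted results are these.

**(Q1)** [Xu, Theorem 1.1]; see also [CT, Corollary 6.2]. *Every klt Fano variety of positive dimension has a nonconstant free rational curve in its smooth locus.* This is the only recent preprint result used in the proofs.

**(Q2)** [HLS, Theorem 5.6]. *Fix $n$ and $b\in(0,1]^m$. One can write $b$ as a positive convex combination of rational points $b^j$ of the smallest rational affine subspace containing $b$, with the following property. Whenever $(X,\sum b_lB_l)$ is lc of dimension $n$, with the $B_l$ distinct prime divisors, every $(X,\sum_l b^j_lB_l)$ is lc.*

**(Q3)** [Amb, Proposition 2.1]. *For a subvariety $T$ of a klt pair, the mld at a general closed point of $T$ equals $\dim T$ plus the mld at the generic point of $T$.*

## 2. A finite-dimensional space of curve germs

### 2.1. Arcs and their types

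Let $X$ be an affine klt variety of dimension $n$. Choose a finite surjective morphism $x=(x_1,\dots,x_n):X\to\mathbb A^n$ of degree at least two. Choose $y\in\mathcal O(X)$ generating the function field over $\mathbb C(x)$. Let $\Phi(x,y)$ be its monic minimal polynomial, and put $J=\partial\Phi/\partial y$.

Then $X$ is the normalization of $H=\{\Phi=0\}$. Where $J\neq0$, we have $X=H$ and $x$ is étale. Replacing $y$ by $g(x)y$ multiplies $J$ by a positive power of $g(x)$. So we may require $J$ to vanish on any given proper closed subset of $X$. The divisor
$$R=\operatorname{div}(dx_1\wedge\dots\wedge dx_n)$$
is an effective $\mathbb Q$-Cartier Weil divisor supported in $\{J=0\}$.

Fix a projective resolution $\rho:U\to X$, an isomorphism where $J\ne0$, such that $\rho^{-1}\{J=0\}=\bigcup E_i$ has simple normal crossings.

An *arc* is a morphism $\gamma:\operatorname{Spec}K[[t]]\to X$ with $0<\operatorname{ord}\gamma^*J<\infty$, where $K\supset\mathbb C$ is algebraically closed. Such arcs on $H$, $X$ and $U$ correspond bijectively. The *type* of $\gamma$ is $\mathbf m=(m_i)=(\operatorname{ord}\gamma^*E_i)$.

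Let $v_\gamma$ be the monomial valuation with these weights along the stratum containing $\gamma(0)\in U$. Put
$$A(\gamma)=A_X(v_\gamma)=\sum m_i\,a(E_i,X,0)>0.$$
If $D$ is $\mathbb Q$-Cartier and supported in $\{J=0\}$, then $v_\gamma(D)=\operatorname{ord}\gamma^*D$.

The Jacobian of $x\circ\rho$ has divisor $K_{U/X}+\rho^*R$. Write $\delta(\mathbf m)$ for its order along $\gamma$, and $|\mathbf m|=\sum m_i$. Then
$$\kappa(\mathbf m):=|\mathbf m|+\delta(\mathbf m)=A(\gamma)+v_\gamma(R)\in\mathbb Z.\tag{2.1}$$

Call $\gamma$ *simple* if it meets exactly one $E_i$, transversally, and this $E_i$ is not exceptional. In that case $A(\gamma)=1$, and $v_\gamma$ takes integer values on Weil divisors.

Fix $e\ge1$. Only finitely many types have $\operatorname{ord}\gamma^*J\le e$. For these types and all $k\gg0$, the following hold.

**(J1)** Two arcs that agree on $H$ modulo $t^{k-1}$ agree on $U$ modulo $t^{e+1}$. In particular, they have the same type. The same holds on any finitely many prescribed projective modifications of $X$ that are isomorphisms where $J\neq0$.

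**(J2)** For $\ell\ge k$, the jets $\beta:\operatorname{Spec}\mathbb C[t]/(t^\ell)\to U$ of type $\mathbf m$ form a smooth scheme of pure dimension $n\ell-|\mathbf m|$. The nonempty fibres of $\beta\mapsto x\circ\beta$ have dimension $\delta(\mathbf m)$.

Statement (J1) follows from the change-of-variables lemma [DL, Lemma 3.4], and (J2) is its generically finite version. Indeed, put $\delta=\delta(\mathbf m)$ and extend $x\circ\beta$ to a formal arc of $\mathbb A^n$. By Hensel's lemma, each jet in the fibre agrees modulo $t^{\ell-\delta}$ with one of the finitely many lifts of that arc. For each lift, Smith normal form shows that these jets form an affine space of dimension $\delta$.

### 2.2. The scheme $\mathcal N$

We use two families of curves $C\to S$:

* the *disc case*, where $S$ is a point and $C=\mathbb A^1_t$;
* the *nodal case*, where $S=\mathbb A^1_c$ and $C=\{u_+u_-=c\}$.

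In the disc case, let $P$ be the space of polynomials in $t$ of degree at most $ke$. In the nodal case, let $P$ consist of sums of such a polynomial in $u_+$ and one in $u_-$. Then $P$ surjects onto the functions on every subscheme of length at most $ke$ of a fibre.

Let $\mathcal N$ parametrize tuples $(c,Q,x,y)$, where $Q$ is an effective Cartier divisor of degree $e$ on $C_c$ and $(x,y)\in P^n\times P$, such that
$$\Phi(x,y)\in I_Q^k,\qquad J(x,y)\text{ generates }I_Q\text{ near }Q.$$
This is locally closed in $\operatorname{Hilb}^e(C/S)\times P^{n+1}$, hence of finite type.

In the completion along $Q$, there is a unique $y^*\equiv y\bmod I_Q^{k-1}$ with $\Phi(x,y^*)=0$. To see this, write $I_Q=(q)$ and $y^*=y+q^{k-1}\eta$, divide the equation by $q^k$, and apply Hensel's lemma.

Thus a geometric point $\nu$ of $\mathcal N$ determines one arc for each branch of $C_c$ at a point of $Q$. We call these the *arcs of $\nu$*. Their types divide $\mathcal N$ into finitely many constructible *strata*. In defining strata we record which arcs lie at the node. In the disc case we may also require a specified arc to lie at $t=0$.

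A *family of germs* consists of a point $c\in S(K[[s]])$ and morphisms to $X$ from the completions of $C\times_S\operatorname{Spec}K[[s]]$ at finitely many points of the closed fibre. We require the zero scheme $Q$ of $J$ to be finite and flat of degree $e$ over $K[[s]]$.

**Lemma 2.1.** *Given a family of germs, there is a $K[[s]]$-point of $\mathcal N$ whose arcs agree with those of the family on $H$ modulo $t^{k-1}$, on both the closed and the geometric generic fibre. Suppose that the closed fibre of the family consists of the arcs of $\nu\in\mathcal N(K)$, all at smooth points. Then the closed point can be taken to be $\nu$.*

*Proof.* Choose $(x,y)\in P^{n+1}\otimes K[[s]]$ agreeing with the given coordinates modulo $I_Q^k$ for $x$, and modulo $I_Q^{k-1}$ for $y$. Taylor's formula gives the defining conditions of $\mathcal N$. The restriction map to $\mathcal O_{kQ}^n\oplus\mathcal O_{(k-1)Q}$ is a surjection of free $K[[s]]$-modules. So such a choice exists, and any choice modulo $s$ lifts. ∎

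**Lemma 2.2.** *Let $D\ge0$ be $\mathbb Q$-Cartier and supported in $\{J=0\}$. Take a $K[[s]]$-point of $\mathcal N$ and a point $p\in Q$ of the closed fibre. The sum of $v_\gamma(D)$ over the arcs at $p$ equals the sum over the arcs of the geometric generic fibre whose base points specialize to $p$. If $c=0$ identically, this holds on each branch separately.*

*Proof.* The solution $y^*$ exists over $K[[s]]$ and maps the completed surface at $p$ to $H$. This surface is normal unless $p$ is the node and $c=0$ identically. In that case, pass to its two smooth branches. The map then lifts to $X$. The pullback of a Cartier multiple of $D$ is finite and flat over $K[[s]]$, and the two sums compute its degree, divided by that multiple. ∎

Joining points by curves, we see that $r(\nu)=\sum_\gamma v_\gamma(R)$, summed over the arcs of $\nu$, is constant on connected components of $\mathcal N$. Put $N_0=(n+1)\dim P-(k-1)e$.

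**Lemma 2.3.**

1. *A stratum with smooth $C_c$ has pure dimension*
$$\dim S+N_0-r-\sum_\gamma(A(\gamma)-1).$$
*In the disc case, requiring a specified arc to lie at $t=0$ lowers this by one.*
2. *A stratum with $c=0$ and arcs $\gamma_\pm$ at the node has dimension at most*
$$N_0-r+n-A(\gamma_+)-A(\gamma_-)-\sum_{\gamma\ne\gamma_\pm}(A(\gamma)-1).$$

*Proof.* We first prove the upper bounds. Fix $c$ and $x\in P^n$. The curve $\Phi(x,y)=0$ over $C_c$ has only finitely many branches on which $J$ vanishes without vanishing identically. So there are finitely many possibilities for $(Q,y^*)$. For each of them, $y$ ranges over an affine space of dimension $\dim P-(k-1)e$.

It remains to count the parameters of $x$. Put $e_\gamma=\operatorname{ord}\gamma^*J$. By (J2), an arc of type $\mathbf m$ at a given smooth point confines $x\bmod t^{ke_\gamma}$ to a set of codimension $\kappa(\mathbf m)$. Conditions at different points are independent by the choice of $P$. Each movable point adds one parameter.

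At the node, the pair of jets of $x$ is confined to a set of codimension $\kappa(\mathbf m_+)+\kappa(\mathbf m_-)$. The space $P^n$ surjects onto the pairs of jets with equal constant terms, which form a subspace of codimension $n$. So the node imposes at least $\kappa(\mathbf m_+)+\kappa(\mathbf m_-)-n$ conditions. Both upper bounds now follow from (2.1).

For the lower bound in (1), let the types be $\mathbf m_1,\dots,\mathbf m_a$, with $J$-orders $e_j$. Consider the scheme parametrizing:

* a point $c$ and distinct points $p_1,\dots,p_a\in C_c$;
* jets $\beta_j$ from the divisor $ke_jp_j$ to $U$, of type $\mathbf m_j$;
* elements $(x,y)\in P^{n+1}$ agreeing with the coordinates of $\beta_j$ to order $ke_j$ for $x$, and to order $(k-1)e_j$ for $y$.

It has pure dimension $\dim S+N_0+a-\sum|\mathbf m_j|$. By (J1) it maps onto the stratum. By (J2) its fibres have dimension at most $\sum\delta(\mathbf m_j)$. This gives the lower bound for every component. The same argument applies with $p_1=0$. ∎

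## 3. Moving curves off the singular locus

**Lemma 3.1.** *Let $(F,\Delta)$ be a projective klt pair of positive dimension, with $-(K_F+\Delta)$ ample and $\Delta=\sum(1-1/m_i)Z_i$ for positive integers $m_i$. Let $F^\circ$ be an open set, with complement of codimension at least two, on which $F$ and $\operatorname{Supp}\Delta$ are smooth. Let $\mathcal F$ be the associated root stack over $F^\circ$. Then there is a nonconstant $g:\mathbb P^1\to\mathcal F$ with $g^*T_{\mathcal F}$ globally generated.*

*Proof.* Put $L=-(K_F+\Delta)$, and form the projective cone
$$W=\operatorname{Proj}\Big(\bigoplus_{j\ge0}H^0(F,\lfloor jL\rfloor)\Big)[z],\qquad\deg z=1.$$
The denominators of $L$ are exactly the $m_i$. By the standard formulas for orbifold cones [Ko04], $W$ is klt and $-K_W\sim\mathcal O(2)$ is ample.

Over $F^\circ$, the complement of the vertex is the coarse space of a line bundle on $\mathcal F$. The nontrivial stabilizers of this line bundle occur in codimension two. Hence there is a smooth open set $W^\circ\subset W$, with complement of codimension at least two, and a smooth morphism $W^\circ\to\mathcal F$ whose fibres contain no complete curves.

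By (Q1), the smooth locus of $W$ contains a free rational curve. A general deformation of it lies in $W^\circ$ [Ko96, II.3.7]. Its projection to $\mathcal F$ is the required curve. ∎

**Proposition 3.2.** *There are an integer $d>0$ and an open set $U^\circ\subset U$, with complement of codimension at least two, such that the following holds for every $e$ and all $k\gg0$.*

*Call an arc removable if its closed point lies in $U^\circ$ and its order along every $\rho$-exceptional divisor is divisible by $d$. Let $\nu$ be a geometric point of $\mathcal N$ with $C_c$ smooth, all of whose arcs are removable. Then $\nu$ lies in the closure of a stratum all of whose arcs are simple.*

*In the disc case, one may exempt an arc at $t=0$ from both the hypothesis and the conclusion, keeping its position and type.*

*Proof.* Let $D_0$ be the reduced exceptional divisor of $\rho$. Since $X$ is klt, $K_U+D_0-\rho^*K_X$ is effective with support $D_0$. By [Bir12, Theorem 1.8], a $(K_U+D_0)$-MMP over $X$ with scaling,
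$$U=U_0\dashrightarrow U_1\dashrightarrow\dots\dashrightarrow U_N,$$
ends with $U_N\to X$ small. Each $(U_j,D_j)$ is $\mathbb Q$-factorial and dlt.

By descending induction we construct integers $d_j$ and open sets $U_j^\circ$, with complements of codimension at least two, on which $U_j$ and $D_j$ are smooth. These define *$j$-removable* arcs as in the statement, and we prove the proposition for such arcs.

Take $k$ large enough for (J1) on all the $U_j$. By Lemma 2.1, it suffices at each step to deform each arc separately over $K[[s]]$. An arc that needs no change, including the exempted one, is given the constant deformation.

*The last model.* Put $d_N=1$. Let $U_N^\circ$ be the preimage of the open set of $X$ where $\rho$ is an isomorphism and $\{J=0\}_{\rm red}$ is smooth. Choose formal coordinates in which this divisor is $z_1=0$. Replacing $z_1(t)$ by $z_1(t)+s$ deforms an $N$-removable arc to simple arcs.

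*A flip.* Put $d_j=d_{j+1}$, and obtain $U_j^\circ$ by removing the flipped locus from $U_{j+1}^\circ$.

*A divisorial contraction* $\varphi:U_j\to U_{j+1}$. Write $D_j=E+D'$, where $E$ is the contracted divisor. Choose a multiple $d'$ of $d_{j+1}$ so large that
$$-(K_{U_j}+E+(1-1/d')D')$$
is $\varphi$-ample. The corresponding pair is plt.

At the generic point of a divisor on $E$ that lies in $D'$, the pair $(U_j,D_j)$ has normal crossings. Along any other divisor on $E$, the pair $(U_j,E)$ is generically, étale locally, a product of a smooth variety with $(\mathbb A^2,\text{axis})/\mu_m$. Choose an open set $V\subset U_j$ such that:

* $U_j\setminus V$ and $E\setminus V$ have codimension at least two in $U_j$ and $E$, respectively;
* $V\setminus E\subset\varphi^{-1}(U_{j+1}^\circ)$;
* only the local forms just described occur along $E\cap V$.

This is possible because a subvariety of codimension at least two that is not contained in $E$ meets $E$ in codimension at least two in $E$.

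Let $\mathcal V$ be the canonical smooth Deligne–Mumford stack of $V$, with a $d'$-th root taken along $D'$. The reduced preimage $\mathcal E$ of $E$ is a smooth Cartier divisor. It is the root stack over $E\cap V$ associated with $\operatorname{Diff}_E((1-1/d')D')$.

By adjunction, Lemma 3.1 applies to a general fibre of $E\to\varphi(E)$. That fibre has trivial normal bundle in $\mathcal E$. We obtain $g:\mathbb P^1\to\mathcal E$ with $g^*T_{\mathcal E}$ globally generated. Since $-E$ is $\varphi$-ample, $\deg g^*\mathcal O(\mathcal E)=-d''<0$.

Free deformations of $g$ pass through every geometric point of a dense open set $E^\circ\subset E\cap V$. We may take $E^\circ$ disjoint from $D'$ and $\operatorname{Sing}U_j$. Put
$$U_j^\circ=V\setminus(E\setminus E^\circ),\qquad d_j=d'd''.$$

A $j$-removable arc that misses $E$ is already $(j+1)$-removable. So let $\gamma$ be a $j$-removable arc meeting $E$ with order $m$. Let $\Sigma$ be the blow-up of the closed point of $\operatorname{Spec}K[[t,s]]$. Let $\Gamma$ be its exceptional curve, and $L$ the strict transform of $\{s=0\}$. Composing a deformation of $g$ with a cover of $\mathbb P^1$, we obtain a free curve $g:\Gamma\to\mathcal E$ with
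$$g(\Gamma\cap L)=\gamma(0),\qquad \deg g^*\mathcal O(\mathcal E)=-m.$$

Consider $\mathcal P=\mathcal V\times_{[\mathbb A^1/\mathbb G_m]}\Sigma$, where the two maps are given by the divisors $\mathcal E$ and $m\Gamma$. It is smooth over $\Sigma$, with relative tangent bundle the pullback of $T_{\mathcal V}(-\log\mathcal E)$.

The arc $\gamma$ gives a section of $\mathcal P$ over $L$. The curve $g$, together with an isomorphism $g^*\mathcal O(\mathcal E)\cong\mathcal O(m\Gamma)|_\Gamma$, gives a section over $\Gamma$. After scaling this isomorphism, the two sections glue. For $a\ge1$, the obstruction to extending a section from $L+a\Gamma$ to $L+(a+1)\Gamma$ lies in
$$H^1\big(\Gamma,\ g^*T_{\mathcal V}(-\log\mathcal E)\otimes\mathcal O(a-1)\big).$$
This group vanishes, because $g^*T_{\mathcal V}(-\log\mathcal E)$ is an extension of $g^*T_{\mathcal E}$ by $\mathcal O$.

By Grothendieck's existence theorem, the resulting formal map to $V$ algebraizes, as does the pullback of the root of $D'$. We obtain $G:\Sigma\to V$ with
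$$G|_L=\gamma,\qquad G^*E=m\Gamma,\qquad G^*D'\text{ divisible by }d'.$$
Since $X$ is affine, the composite $\Sigma\to X$ factors through $\operatorname{Spec}K[[t,s]]$. This is a deformation of $\gamma$. Its generic fibre avoids $E$, so all its arcs are $(j+1)$-removable. This completes the induction. ∎

## 4. Two applications of Krull's theorem

**Proof of Theorem D.** Write $v=m\operatorname{ord}_E$. If $m=0$ or $E$ is a divisor on $X$, take $v_\pm=0$. Otherwise, we first prove the bound $n=\dim X$.

Shrink $X$ to an affine open set meeting the center of $v$. Replace the $D_j$ by linearly equivalent effective divisors. In Section 2, arrange that $J$ vanishes on the $D_j$ and on the center of $v$, and that $E$ is one of the $E_i$.

Take $d$ and $U^\circ$ from Proposition 3.2. Replacing $d$ by a multiple, assume that $d>m$ and $d\operatorname{ord}_E(D_j)\in\mathbb Z$ for all $j$. Let $\gamma$ be an arc transversal to $E$ at a point of $U^\circ$ lying on no other $E_i$. On the surface $u_+u_-=s^d$, consider
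$$h=u_+^m\,(1+s^{d-m}/u_+)^d .$$
This function is regular, because $u_+^{m-i}s^{(d-m)i}=u_-^{i-m}s^{m(d-i)}$ for $m<i\le d$. On $s=0$ it equals $u_+^m+u_-^{d-m}$. On the generic fibre it has a single zero, of order $d$.

Apply Lemma 2.1 to $\gamma\circ h$ in the nodal case, with $c=s^d$ and $e=d\operatorname{ord}_EJ$. The closed point $\nu_0$ has two arcs, both at the node, with valuations $m\operatorname{ord}_E$ and $(d-m)\operatorname{ord}_E$. The generic point has one arc, which is removable.

By Proposition 3.2, $\nu_0$ lies in the closure $\mathcal M$ of a component of a stratum with $c\neq0$ and only simple arcs. By Lemma 2.3(1), $\dim\mathcal M=1+N_0-r$. Let $\mathcal Z$ be a component of $\mathcal M\cap\{c=0\}$ through $\nu_0$. Krull's theorem gives
$$\dim\mathcal Z=N_0-r.$$

Let $\nu\in\mathcal Z$ be general, and let $\gamma'$ be an arc of $\nu$ at a smooth point. The point $\nu$ is a specialization of points with only simple arcs. By Lemma 2.2, $v_{\gamma'}(R)$ and all $v_{\gamma'}(D_j)$ are therefore integers. By (2.1), $A(\gamma')$ is a positive integer.

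If the node is not in $Q$, put $v_\pm=0$. Otherwise let $v_\pm$ be the valuations of the two arcs at the node. Lemma 2.3(2) then gives $A_X(v_+)+A_X(v_-)\le n$.

By Lemma 2.2, the total order of $D_j$ on each of the two axes is constant along $\mathcal Z$. Arcs away from the node contribute integers. Comparing with $\nu_0$, we obtain
$$v_+(D_j)\equiv m\operatorname{ord}_E(D_j),\qquad v_-(D_j)\equiv(d-m)\operatorname{ord}_E(D_j)\equiv-v(D_j)\pmod{\mathbb Z}.$$

Finally, we replace $n$ by the codimension of the center. Let $X'\subset X$ be a general complete intersection whose dimension is that codimension. Apply the result to $X'$, the divisors $D_j|_{X'}$, and $m\operatorname{ord}_{E'}$, where $E'$ is a component of $E\cap\rho^{-1}X'$. This gives valuations $v'_\pm$.

Let $v_\pm$ be the monomial valuations on $U$ with weights $v'_\pm(E_i)$. Adjunction gives $A_X(v_\pm)\le A_{X'}(v'_\pm)$. Since $\rho^*D_j$ is supported on $\bigcup E_i$, we also have $v_\pm(D_j)=v'_\pm(D_j|_{X'})$. ∎

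The disc case gives the semicontinuity that we need. The statement follows from [La]; we include a short independent proof.

**Proposition 4.1.** *Let $(X,B)$ be a $\mathbb Q$-factorial klt pair, $E$ a prime divisor over $X$ with center $T$, and $o\in T$ a closed point. Then*
$$\operatorname{mld}_o(X,B)\le a(E,X,B)+\dim T.$$
*Consequently, the function $o\mapsto\operatorname{mld}_o(X,B)$ on closed points is at most $\dim X$ and is lower semicontinuous.*

*Proof.* Assume that $X$ is affine and that $J$ vanishes on $T\cup\operatorname{Supp}B$. Choose $U$ so that $E$ is one of the $E_i$ and $\rho^{-1}(o)$ is a union of some $E_i$.

At a point of $E\cap\rho^{-1}(o)$, choose formal coordinates $z_i$ adapted to $\bigcup E_i$, with $E=\{z_1=0\}$. Consider the family of germs
$$z_1=\lambda_1t,\qquad z_i=\lambda_i(t-is)^d\quad(2\le i\le n).$$
Its generic fibre has an arc at $t=0$ with valuation $\operatorname{ord}_E$. For general constants $\lambda_i$, its other arcs have their closed points in $U^\circ$, so they are removable.

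By Lemma 2.1 and Proposition 3.2, the closed point $\nu_0$ lies in the closure $\mathcal M$ of a component of a stratum with this arc type at $t=0$ and all other arcs simple. By Lemma 2.3(1),
$$\dim\mathcal M=N_0-r-a(E,X,0).$$

Evaluation of $x\in P^n$ at $t=0$ maps $\mathcal M$ into the image of $T$ in $\mathbb A^n$. Hence a component $\mathcal Z\ni\nu_0$ of the fibre through $\nu_0$ has codimension at most $\dim T$ in $\mathcal M$.

Let $\gamma$ be the arc at $t=0$ of a general point of $\mathcal Z$. As in the preceding proof, all its other arcs have $A\ge1$. Lemma 2.3(1) gives $A(\gamma)\le a(E,X,0)+\dim T$. Lemma 2.2 gives $v_\gamma(B)\ge\operatorname{ord}_E(B)$.

Along $\mathcal Z$, the point $\gamma(0)\in X$ lies in a fixed fibre of the finite map $X\to\mathbb A^n$. By the lifting in the proof of Lemma 2.2, it specializes to $o$ at $\nu_0$. So it equals $o$. Since $\rho^{-1}(o)$ is a union of some $E_i$, the center of $v_\gamma$ is $o$. This proves the inequality.

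Taking $E$ to be a divisor on $X$ gives the bound $\dim X$. Semicontinuity follows by applying (Q3) to each component of the closure of a sublevel set. ∎

## 5. Counting valuations with log discrepancy below $2+\varepsilon$

In this section $n\ge3$ is arbitrary. For a variety $V$, put
$$\chi(V)=\sum_j(-1)^j\dim\operatorname{Gr}^W_{2n-4}H^j_c(V,\mathbb Q).$$
This invariant is additive. If $\dim V\le n-2$, it counts the components of dimension $n-2$.

**Lemma 5.1.**

1. *If $D$ is normal and projective of dimension $n-1$, then $\chi(D)\ge0$.*
2. *If $Y$ is terminal and projective of dimension $n$, then*
$$\chi(Y)\ge-\#\{E\mid a(E,Y,0)=2,\ \operatorname{codim}\operatorname{center}_YE=3\}.$$

*Proof.* In both cases the singular locus has dimension at most $n-3$, so it does not contribute to $\chi$.

(1) Poincaré duality gives $\chi(D)\ge-\dim\operatorname{Gr}^W_2H^1(D_{\rm reg})$. This group is the space of cohomological relations among the exceptional divisors of a log resolution. It vanishes by the negativity lemma.

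(2) Duality gives $\chi(Y)\ge-\dim\operatorname{Gr}^W_4H^3(Y_{\rm reg})$. Let $Y'$ be a general three-dimensional complete intersection in $Y$. By the Lefschetz theorem for smooth quasi-projective varieties [GM], $H^3(Y_{\rm reg})$ injects into $H^3(Y'\cap Y_{\rm reg})$.

Let $L_p$ be the link in $Y'$ of a point $p\in Y'\cap\operatorname{Sing}Y$. There is an exact sequence
$$H^3(Y')\to H^3(Y'\cap Y_{\rm reg})\to\bigoplus_pH^3(L_p).$$
Its first term has weights at most three. Thus $\dim\operatorname{Gr}^W_4H^3(Y_{\rm reg})$ is at most the rank of $H^3(Y_{\rm reg})\to\bigoplus_p H^3(L_p)$.

Let $j:Y_{\rm reg}\to Y$ be the inclusion. The last map factors through the global sections of the local systems $R^3j_*\mathbb Q$ on dense open subsets of the $(n-3)$-dimensional components of $\operatorname{Sing}Y$. Fix such a component, with generic point $\eta$ and transversal link $L$. Let $a$ be the dimension of the monodromy invariants of $H^3(L,\mathbb Q)$. It suffices to find $a$ divisors centered at $\eta$ with log discrepancy two.

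For an isolated rational singularity, the analytic class group is $H^2(L,\mathbb Z)$ [Fl, Satz 6.1]. By Artin approximation and étale comparison, the Kummer map therefore identifies $\operatorname{Cl}(\mathcal O^{sh}_{Y,\eta})\otimes\mathbb Q_\ell$ with the geometric generic stalk of $R^2j_*\mathbb Q_\ell(1)$, compatibly with the Galois action. In particular, the monodromy is finite. Since $H^3(L)$ is dual to $H^2(L)$, averaging gives
$$a=\operatorname{rank}\operatorname{Cl}(\mathcal O^h_{Y,\eta}).$$

Choose an étale neighbourhood $(Y_1,\eta_1)$ of $\eta$, with the same residue field, that carries $a$ Weil divisors independent in the local class group. Let $Y_2\to Y_1$ be a small $\mathbb Q$-factorialization. Its fibre over $\eta_1$ has dimension at most one.

By the base point free theorem, a divisor that is numerically trivial on this fibre has $\mathbb Q$-Cartier image near $\eta_1$. So the fibre contains at least $a$ irreducible curves. Their generic points have codimension two in the terminal variety $Y_2$, and hence are smooth points. Blowing them up gives $a$ distinct divisors of log discrepancy two.

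Divisors centered at $\eta_1$ correspond bijectively to divisors centered at $\eta$, because the residue fields agree. This proves (2). ∎

**Proposition 5.2.** *Let $(X_i,B_i)$ be an infinite sequence of flips of projective klt pairs, and put $A_i=A_{X_i,B_i}$. There are $\varepsilon>0$ and a finite set $\Theta$ such that, for every compact set $I\subset(-\infty,2+\varepsilon)\setminus\Theta$,*
$$\limsup_{i\to\infty}\ \#\{v\mid A_i(v)\in I\}<\infty.$$

*Proof.* **Step 1: terminalizations.** The functions $A_i$ are nondecreasing in $i$. After truncating the sequence, the finite set of exceptional divisors with $A_i\le1$ is independent of $i$. Extract these divisors by [BCHM, Corollary 1.4.3]. This gives crepant projective $\mathbb Q$-factorial terminal pairs
$$\Big(Y_i,\ \sum_l b_{l,i}D_{l,i}\Big).$$
The $Y_i$ are isomorphic in codimension one. Each sequence $b_{l,i}$ is nonincreasing; let $\beta_l\ge0$ be its limit. In the rest of the proof, "exceptional" means exceptional over the $Y_i$.

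Let $\Theta$ consist of $1$ and all numbers in $[1,2]$ of the forms
$$2-\sum n_l\beta_l\quad(n_l\in\mathbb Z_{\ge0}),\qquad 1+k(1-\beta_l)\quad(k\in\mathbb Z_{\ge1}).$$
This set is finite. Choose $0<\varepsilon<1$ such that:

* every $b_{l,0}$ is at most $1-\varepsilon$;
* every exceptional divisor has $A_0\ge1+\varepsilon$;
* no number $1+k(1-\beta_l)$ lies in $(2,2+\varepsilon]$.

**Step 2: echoes.** Let $V\subset Y_i$ be a subvariety of codimension two. Then $Y_i$ is smooth at its generic point. If $D_{l,i}$ contains $V$ and is smooth there, blow up $V$. Then repeatedly blow up the intersection of the newest exceptional divisor with the transform of $D_{l,i}$. Following [AHK], call the $k$-th divisor obtained the *$k$-th echo*.

If no other component contains $V$, the $k$-th echo has log discrepancy $1+k(1-b_{l,i})$. In that case, every other divisor with center $V$ has log discrepancy at least $3-b_{l,i}\ge2+\varepsilon$. If $V$ lies in no component, only its first blow-up has log discrepancy below three. We also call that divisor an echo; its log discrepancy is two.

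We claim that, for fixed $i$, all but finitely many exceptional divisors $E$ with $A_i(E)<2+\varepsilon$ are echoes of these two kinds. Take a log resolution $W\to Y_i$ on which the transforms of the $D_{l,i}$ are disjoint. Let $\Xi$ be the sum of these transforms and the exceptional divisors. Then
$$A_i(E)=A_{W,\Xi}(E)+\sum_{G\subset\Xi}\operatorname{ord}_E(G)A_i(G).$$

If the center of $E$ lies in an exceptional $G$, the nonnegative integer $A_{W,\Xi}(E)$ must vanish. So $E$ is monomial with bounded weights, which leaves finitely many choices. Otherwise, $W\to Y_i$ is an isomorphism at the generic point of the center. A center of codimension at least three would then give $A_i(E)\ge2+\varepsilon$. The claim follows.

**Step 3: a difficulty function.** Given $I$, choose a nonincreasing function $f:\mathbb R\to\mathbb R_{\ge0}$ such that:

* $f=0$ on $[2+\varepsilon,\infty)$;
* $f(a)=2+\varepsilon-a$ for $a\in I\cup\Theta$;
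* $f$ is constant near each point of $\Theta$.

After a further truncation, $f(1+k(1-b_{l,i}))=f(1+k(1-\beta_l))$ for all $i,k,l$. Put
$$c_l=\sum_{k\ge1}f(1+k(1-\beta_l))-\varepsilon=\beta_l+\sum_{k\ge2}f(1+k(1-\beta_l))\ge0 .$$

For $V\subset Y_i$ of codimension two, let $n_l(V)$ be the number of prime divisors of the normalization $D_{l,i}^\nu$ that map onto $V$. Put
$$\sigma_i(V)=\sum_{\operatorname{center}E=V}f(A_i(E))-\varepsilon-\sum_ln_l(V)c_l .$$
By Step 2, this vanishes for all but finitely many $V$. Define
$$\mathfrak d_i=\varepsilon\chi(Y_i)+\sum_lc_l\,\chi(D^\nu_{l,i})+\sum_V\sigma_i(V)+\sum_{\operatorname{codim}\operatorname{center}E\ge3}f(A_i(E)).$$
All these sums have finitely many nonzero terms.

**Step 4: $\mathfrak d_i\ge0$.** We first show that $\sigma_i(V)\ge0$. Terminality gives $\sum_l b_{l,i}\operatorname{mult}_VD_{l,i}<1$. Moreover $\operatorname{mult}_VD_{l,i}\ge n_l(V)$. So the first blow-up of $V$ contributes at least
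$$f\Big(2-\sum n_l(V)\beta_l\Big)=\varepsilon+\sum n_l(V)\beta_l.$$

The terms with $k\ge2$ in $c_l$ vanish unless $\beta_l\ge1/2$. At most one component with $\beta_l\geq 1/2$ contains $V$, and it has multiplicity one there. Its $k$-th echo has log discrepancy at most $1+k(1-\beta_l)$. These echoes supply the remaining terms, so $\sigma_i(V)\ge0$.

Each divisor counted in Lemma 5.1(2) has $A_i\le2$, so it contributes at least $\varepsilon$ to the last sum in $\mathfrak d_i$. Lemma 5.1 now gives $\mathfrak d_i\ge0$.

**Step 5: comparison.** Let $Y^\circ$ be a common open subset of $Y_0$ and $Y_i$ whose complements have codimension at least two. Consider a codimension-two component $V$ of $Y_i\setminus Y^\circ$. By additivity, it contributes $\varepsilon+\sum n_l(V)c_l$ to the $\chi$-terms of $\mathfrak d_i$. This exactly cancels the amount subtracted in $\sigma_i(V)$. The same holds on $Y_0$.

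Over $Y^\circ$, the $\chi$-terms and the subtracted amounts agree on the two models. Hence
$$\sum_{E\text{ exceptional}}\big(f(A_0(E))-f(A_i(E))\big)=\mathfrak d_0-\mathfrak d_i\le\mathfrak d_0 .$$
Every summand is nonnegative.

Suppose that $E$ is exceptional and $A_i(E)\in I$. By Step 2, either $E$ belongs to a fixed finite set, or $f(A_0(E))=f(\theta)$ for some $\theta\in\Theta$. In the second case, its summand is at least $\operatorname{dist}(I,\Theta)>0$. So the number of such $E$ is bounded independently of $i$.

It remains to consider the other valuations. Multiples $m\operatorname{ord}_E$ of exceptional divisors with $m\ge2$ have $A_i>2+\varepsilon$. The divisors $D_{l,i}$ contribute boundedly many multiples. Positive multiples of all other divisors on $Y_i$ have positive integer log discrepancy, which lies outside $I$. ∎

## 6. Proofs of the main results

**Proof of Theorem C.** We may assume that the sequence is infinite. Write $B_i=\sum_{l=1}^mb_lB_{l,i}$ with $b_l>0$. Put
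$$\theta_i(v)=\big(A_{X_i}(v),v(B_{1,i}),\dots,v(B_{m,i})\big)\in\mathbb Q^{m+1},\qquad\lambda(\theta)=\theta_0-\sum b_l\theta_l .$$
Then $A_i(v)=\lambda(\theta_i(v))$. Let $\Lambda$ be the smallest subspace of $(\mathbb R^{m+1})^*$ that is defined over $\mathbb Q$ and contains $\lambda$.

*Claim.* For each integral $\mu\in\Lambda$, the numbers $\mu(\theta_i(v))$ have bounded denominators, as $i$ varies and $v$ ranges over valuations whose center on $X_i$ has codimension at most five.

Suppose that the denominators tend to infinity along a sequence $(i_k,v_k)$. Then $i_k\to\infty$, because each $X_i$ is $\mathbb Q$-factorial. Let $G_k\subset(\mathbb R/\mathbb Z)^{m+1}$ be the finite cyclic group generated by $\theta_{i_k}(v_k)$.

Pass to a subsequence along which $G_k$ converges, in the Hausdorff metric, to a closed subgroup $G$. Then $\mu(G)=\mathbb R/\mathbb Z$. So $\mu$ does not vanish on the Lie algebra $\mathfrak g$ of $G$. Since $\mathfrak g$ is defined over $\mathbb Q$, the minimality of $\Lambda$ shows that $\lambda$ does not vanish on $\mathfrak g$ either.

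Take $\varepsilon$ and $\Theta$ from Proposition 5.2, and consider the finite set
$$\Pi=\{p\in\mathbb Z^{m+1}\mid 0\le p_0\le2,\ 0\le p_l\le3/b_l\}.$$
On $\Pi$ we have $\lambda\le2$. Choose a sufficiently small $\xi\in\mathfrak g$ with $\lambda(\xi)\ne0$, and then a sufficiently small open ball $O\ni\xi$. We can arrange that $O\subset(-\tfrac12,\tfrac12)^{m+1}$, that $O\cap(-O)=\emptyset$, and that
$$I:=\lambda(\Pi+\overline O)\cup\lambda(\Pi-\overline O)\subset(-\infty,2+\varepsilon)\setminus\Theta .$$

The image of $O$ in the torus contains infinitely many points of $G$. So the number of points of $G_k$ in this image tends to infinity.

Each such point $g$ is the class of a multiple of $v_k$. Apply Theorem D to this multiple, with the divisors $K_{X_{i_k}}$ and $B_{l,i_k}$. One of the two resulting valuations, say $w$, satisfies
$$A_{X_{i_k}}(w)\le\tfrac52,\qquad\theta_{i_k}(w)\equiv\pm g.$$
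Since the pair is klt, $0\le b_lw(B_{l,i_k})\le5/2$. Therefore $\theta_{i_k}(w)\in\Pi\pm O$, and so $A_{i_k}(w)\in I$. Distinct points $g$ give distinct valuations $w$. This contradicts Proposition 5.2 and proves the claim.

By (Q2), we can write $\lambda=\sum r_j\lambda_j$, with $r_j>0$ and rational $\lambda_j\in\Lambda$, so that $\lambda_j(\theta_i(v))\ge0$ for all $i$ and $v$. By the claim, there is an integer $M>0$ such that the log discrepancies in Theorem C belong to
$$\sum_j r_j\cdot\tfrac1M\mathbb Z_{\ge0}.$$
This set has finite intersection with every bounded interval. ∎

**Proof of Theorem A.** First suppose that $(X_i,B_i)$ is an infinite sequence of flips of projective $\mathbb Q$-factorial klt pairs of dimension $n\le5$. We follow Shokurov's argument [Sho04].

Let $\alpha_i$ be the least log discrepancy of a divisor centered in the $i$-th flipping locus. By Proposition 4.1, $\alpha_i\le n$. By Theorem C, the $\alpha_i$ take finitely many values. After truncation, there is therefore a number $\alpha$ with $\alpha_i\ge\alpha$ for all $i$, and with equality infinitely often.

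Fix $k$ such that, for infinitely many $i$, the flipping locus contains a $k$-dimensional center $T_i$ of a divisor with log discrepancy $\alpha$. By Proposition 4.1, the closed points $o\in X_i$ with
$$\operatorname{mld}_o(X_i,B_i)\le\alpha+k$$
form a closed set $W_i$, which contains $T_i$ whenever $T_i$ is defined.

By [KM, Lemma 3.38], every divisor centered in a flipped locus has log discrepancy greater than $\alpha$. By (Q3), $W_{i+1}$ therefore meets the flipped locus in dimension less than $k$. Let $W_i^\circ$ be the common open subset of $W_i$ and $W_{i+1}$ obtained by removing the flipping and flipped loci.

Write $Z_k(W)$ for the span of the classes of $k$-dimensional subvarieties in the Borel–Moore homology group $H^{BM}_{2k}(W,\mathbb Q)$. Restriction gives
$$Z_k(W_i)\twoheadrightarrow Z_k(W_i^\circ)\cong Z_k(W_{i+1}).$$
The first map kills $[T_i]$, which is nonzero because $W_i$ is projective. Thus the finite numbers $\dim Z_k(W_i)$ never increase and drop infinitely often. This is impossible, so projective $\mathbb Q$-factorial klt flips terminate in dimension at most five.

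The lc case follows by the standard induction on dimension, as at the end of the proof of [HL, Theorem 1.1]. An infinite lc MMP lifts to an infinite sequence of flips of projective $\mathbb Q$-factorial dlt pairs [Fu17, §4.9]. By special termination [Fu07] and the induction hypothesis, these flips eventually avoid the reduced part of the boundary. Deleting that part gives an infinite sequence of klt flips, which we have excluded. ∎

**Proof of Corollary B.** Birkar [Bir07] deduces termination for effective lc pairs of dimension $d$ from the ACC for lc thresholds and special termination in dimension $d$. The first holds by [HMX]. For projective sixfolds, the second follows from Theorem A and [Fu07]. ∎

**Scope.** We do not prove the ACC conjecture of [HL], and termination for arbitrary pairs of dimension at least six is not settled here. In dimension six, Theorem D produces valuations with log discrepancy near three, which is beyond the range of Proposition 5.2.
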